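\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\seq}{\subseteq}
\newcommand{\inv}{^{-1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}

\title[An elementary proof of nonabelian Bogolyubov-Ruzsa]{An elementary proof of the Bogolyubov-Ruzsa theorems for sets of small tripling or small alternation}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We give short, self-contained proofs of Conant's Bogolyubov-Ruzsa theorems for finite sets of small tripling or small alternation in arbitrary groups. In the bounded exponent case, the required subgroup is the stabilizer of a probability measure maximizing a quadratic form. In the general case, we combine Bogolyubov's spectral argument with Jordan's theorem. The proofs use only counting and linear algebra, and give explicit bounds. In particular, we obtain an effective form of Hrushovski's theorem on approximate groups of bounded exponent.
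\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A basic step in Ruzsa's proof \cite{Ruz94} of Freiman's Theorem is Bogolyubov's Lemma \cite{Bog}: if $A$ is dense in a finite abelian group, then $2A-2A$ contains a Bohr neighborhood of bounded complexity. When the exponent is bounded, it contains a subgroup of bounded index. The Bogolyubov-Ruzsa Lemma (see \cite{SanBR}) draws similar conclusions when density is replaced by small doubling.

Conant \cite{Con} extended these results to arbitrary groups. His two main theorems (Theorems \ref{thm:bdd} and \ref{thm:gen} below) concern finite sets of \emph{small tripling}, $|A^3|\leq k|A|$, or \emph{small alternation}, $|AA\inv A|\leq k|A|$. For dense sets they specialize to the following statement, in which
\[
W(A)=(AA\inv)^2\cap A^2A^{-2}\cap (A\inv A)^2\cap A^{-2}A^2.
\]

\begin{theorem}[{\cite[Theorem 1.2]{Con}}]\label{thm:dense}
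Let $G$ be a finite group, and let $A\seq G$ have size at least $\alpha|G|$, where $\alpha>0$.
\begin{enumerate}[$(a)$]
\item If $G$ has exponent at most $r$, then $W(A)$ contains a normal subgroup of $G$ of index $O_{r,\alpha}(1)$.
\item In general, $W(A)$ contains a $(\delta,n)$-Bohr neighborhood in a normal subgroup $H$ of $G$, where $[G:H]$, $\delta\inv$, and $n$ are $O_\alpha(1)$.
\end{enumerate}
\end{theorem}

Both main proofs in \cite{Con} start from the almost-periodicity method of Sanders \cite{SanBS} and Croot and Sisask \cite{CrSi}. The bounded exponent case then invokes the theorem of Hrushovski \cite[Corollary 4.18]{Hru} and Breuillard, Green, and Tao \cite[Theorem 6.15]{BGT} that approximate groups of bounded exponent are close to subgroups. This rests on an ultraproduct construction and the solution of Hilbert's fifth problem. The general case uses saturated extensions of ultraproducts, a theorem of Pillay \cite{Pil} on compactifications of pseudofinite groups, and a stability theorem for approximate homomorphisms. Neither proof gives bounds.

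Other proofs of Bogolyubov's Lemma, valid in amenable groups, were later given by Conant, Hrushovski, and Pillay \cite{CHP} and by Conant and Pillay \cite{CP}. These are also model-theoretic, and Conant and Terry \cite{CT} note that no effective proof was known for finite groups. For bounded exponent, Jing, Kong, and Roy \cite{JKR} recently asked for an effective argument avoiding Hrushovski's Lie model theorem.

In this paper we prove both main theorems of \cite{Con} without any of this machinery. The central result is the following, which also answers the question in \cite{JKR}.

\begin{theorem}\label{thm:core}
Let $A$ be a nonempty finite subset of a group, with $|AA\inv A|\leq k|A|$, and suppose every element of $AA\inv$ has order at most $r$. Then $(AA\inv)^2$ contains a subgroup $H$ such that
\[
|A|\leq (10kr)^{2d^2}|H|,\quad\text{where $d=81r^2k^{10}$.}
\]
\end{theorem}

We finish the introduction by describing the proofs and their sources. For Theorem \ref{thm:core}, we consider the probability measure $u$ that maximizes the chance that two independent samples $x,y$ satisfy $x\inv y\in AA\inv$, less a penalty proportional to $\|u\|_2^2$. The first-order conditions say two things. First, $u$ can be translated to have support in $(AA\inv)^2$, and its stabilizer $H$ then lies in this set too. Second, $u$ is a Lipschitz function of its own convolution with $\one_{AA\inv}$. So differences of translates of $u$ are seen by boundedly many eigenvectors of the convolution operator. An element of bounded order cannot move such a difference only slightly, and a volume bound then shows that $H$ is large.

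Maximizing the adjacency form of a graph over probability measures is the method of Motzkin and Straus \cite{MS}, and the penalized form has been used in graph clustering \cite{PP}. Extracting a subgroup from an extremal object is familiar from Hamidoune's isoperimetric method \cite{Ham}. The comparison of first and second differences goes back to Gleason \cite{Gle}, and the finite-rank truncation is the one in the Peter-Weyl Theorem. What appears to be new is the use of the maximizer $u$, which allows these last two ideas to be applied directly in the given group.

The general case is easier, since its hypotheses make $A$ essentially a dense subset of a finite group. There we follow Bogolyubov's own argument, with eigenspaces in place of characters, and apply Jordan's theorem. Nonabelian spectral arguments of this kind are well established (see \cite{Gow}, \cite{SanId}, and \cite[Appendix B]{GL}), and we claim little originality for this part. To keep the paper self-contained, we include proofs of Jordan's theorem and of the product set estimates we need.

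\section{Definitions, main theorems, and corollaries}\label{sec:results}

For a subset $A$ of a group, write $\bar A=A\cup A\inv\cup\{1\}$. We give the torus $\T^n=(\R/\Z)^n$ the invariant metric $d_n$ for which $d_n(0,t)$ is the largest distance from a coordinate of $t$ to $\Z$.

\begin{definition}
A \textbf{$(\delta,n)$-Bohr neighborhood} in a group $H$ is a set of the form $\{x\in H:d_n(0,\tau(x))<\delta\}$, where $\tau\colon H\to\T^n$ is a homomorphism.
\end{definition}

The other usual product metrics dominate $d_n$, so our results hold for them as well.

Throughout, $k\geq 1$ is real and $m,r$ are positive integers. In the two main theorems, $A$ is a nonempty finite subset of a group $G$, and one of the following holds.
\begin{enumerate}[$(1)$]
\item (small alternation) $|AA\inv A|\leq k|A|$. Here we set $V=AA\inv$ and $W=(AA\inv)^2$.
\item (small tripling) $|A^3|\leq k|A|$. Here we set $V=\bar A$ and $W=W(A)$.
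\end{enumerate}
In both cases, let $\Sigma=\langle V\rangle$, and note that $W\seq V^4$.

\begin{theorem}[Bounded exponent case]\label{thm:bdd}
Assume $(1)$ or $(2)$, and suppose every element of $AA\inv$ has order at most $r$ (as happens if $\Sigma$ has exponent $r$). There is an integer $M\leq (3k^3)^m\exp((2kr)^{O(1)})$ such that:
\begin{enumerate}[$(a)$]
\item $W$ contains a subgroup $H\leq\Sigma$ such that $V^m$ is covered by at most $M$ left cosets of $H$;
\item if $\Sigma=V^m$, then $W$ contains a normal subgroup of $\Sigma$ of index at most $M!$.
\end{enumerate}
\end{theorem}

\begin{theorem}[General case]\label{thm:gen}
Assume $(1)$ or $(2)$, and suppose $\Sigma=V^m$. Let $\alpha=(3k^3)^{-(m+1)}$. Then there are an integer $1\leq n\leq 16\alpha^{-2}$, a normal subgroup $H\leq\Sigma$ of index at most $25^{n^2}$, and an $(\alpha/13,n)$-Bohr neighborhood $B$ in $H$, such that $B\seq W$. If $\Sigma$ is abelian, then one can take $H=\Sigma$.
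\end{theorem}

These are Theorems 2.3 and 2.4 of \cite{Con}, with bounds added and with a weaker hypothesis on orders. Part $(2)(b)$ of \cite[Theorem 2.3]{Con} asks only for a bounded-index normal subgroup of $\langle AA\inv\rangle$ inside $(AA\inv)^2$. Theorem \ref{thm:bdd}$(b)$ provides one, since $W\seq (AA\inv)^2\seq\langle AA\inv\rangle\leq\Sigma$.

Theorems \ref{thm:core} and \ref{thm:bdd} are proved in Section \ref{sec:bdd}. Theorem \ref{thm:gen} is proved in Section \ref{sec:gen}, along with Theorem \ref{thm:dense}.

\section{Product sets}\label{sec:prod}

For nonempty finite subsets $X,Y,Z$ of a group, Ruzsa's triangle inequality states that
\begin{equation}\label{eq:Ruz}
|X|\,|YZ|\leq |YX\inv|\,|XZ|.
\end{equation}
Indeed, if we fix a factorization $p=y_pz_p$ of each $p\in YZ$, then $(x,p)\mapsto(y_px\inv,xz_p)$ is injective. The following consequences are standard; compare \cite[Lemma 3.4]{Tao} and \cite[Proposition 3.2]{Con}.

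\begin{proposition}\label{prop:Ruz}
Let $A$ be a nonempty finite subset of a group, and let $n\geq 1$.
\begin{enumerate}[$(a)$]
\item If $|AA\inv A|\leq k|A|$, then $|(AA\inv)^n|\leq k^{2n-1}|A|$.
\item If $|A^3|\leq k|A|$, then $|AA\inv A|\leq k^3|A|$ and $|\bar A^n|\leq (3k^3)^n|A|$.
\end{enumerate}
In particular, $|V^n|\leq(3k^3)^n|A|$ in both cases $(1)$ and $(2)$.
\end{proposition}
\begin{proof}
Part $(a)$. Let $D=AA\inv$, so that $|D|\leq|DA|=|A\inv D|\leq k|A|$. By \eqref{eq:Ruz},
\[
|A||D^{n+1}|\leq|D^nA||A\inv D|\quad\text{and}\quad |A||(D^{n-1}A)(A\inv A)|\leq|D^n||DA|.
\]
Thus $|D^{n+1}|\leq k|D^nA|\leq k^2|D^n|$.

Part $(b)$. By \eqref{eq:Ruz}, both $|A||A^2A\inv|$ and $|A||A\inv A^2|$ are at most $|A^3||A^{-2}|\leq k^2|A|^2$. Hence $|A||AA\inv A|\leq|A^2||A^{-2}A|\leq k^3|A|^2$. Taking inverses, we see that all products of three factors $A^{\pm1}$ have size at most $k^3|A|$. Write a longer product as $YZ$, where $Z$ has two factors. Then \eqref{eq:Ruz} with $X=A$ gives $|YZ|\leq k^3|YA\inv|$. By induction, a product of at most $n$ factors has size at most $k^{3n}|A|$, and $\bar A^n$ is a union of $3^n$ such products.
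\end{proof}

The next lemma lets us work with a single set of the form $(CC\inv)^2$ in place of $W$.

\begin{lemma}\label{lem:reduce}
Assume $(1)$ or $(2)$. Then there is $C\seq\Sigma$ such that
\[
CC\inv\seq AA\inv,\quad (CC\inv)^2\seq W,\quad |C|\geq|A|/k^3,\quad\text{and}\quad|CC\inv C|\leq k^6|C|.
\]
\end{lemma}
\begin{proof}
In case $(1)$, take $C=Aa\inv$ for any $a\in A$.

In case $(2)$ we have $|A^2|\leq k|A|$, so by pigeonhole there is $x$ such that $X=A\cap xA\inv$ has size at least $|A|/k$. Let $Y=x\inv X=x\inv A\cap A\inv$. From $X\seq A$ and $X\inv X\seq AA\inv$, we get $(XX\inv)^2\seq (AA\inv)^2\cap A^2A^{-2}$. From $Y\seq A\inv$ and $Y\inv Y\seq A\inv A$, we get $(YY\inv)^2\seq(A\inv A)^2\cap A^{-2}A^2$.

Since $Y\inv X\seq A^2$, there is $y$ such that $C=X\cap Yy$ has size at least $|X||Y|/|A^2|\geq|A|/k^3$. Then $CC\inv\seq XX\inv\cap YY\inv$, and so $(CC\inv)^2\seq W$. Finally, $C\seq A$, so $CC\inv\seq AA\inv$ and $|CC\inv C|\leq k^3|A|\leq k^6|C|$.
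\end{proof}

\section{Convolution operators}\label{sec:conv}

A group $G$ acts unitarily on the complex Hilbert space $\ell^2(G)$ by $(gf)(x)=f(g\inv x)$. We write $\|\cdot\|$ for both the $\ell^2$ norm and the operator norm, and $I$ for the identity operator. Given a finite set $D=D\inv$ in $G$, define
\[
(Tf)(x)=\sum_{y\in xD}f(y).
\]
The operator $T$ is self-adjoint, commutes with the action of $G$, and has norm at most $|D|$. Moreover, $\supp(Tf)\seq(\supp f)D$. For finite $\Omega\seq G$, let $T_\Omega=PTP$, where $P$ is the orthogonal projection onto the functions supported in $\Omega$.

\begin{fact}\label{fact:rank}
Fix $\theta>0$, and let $E$ be the orthogonal projection onto the sum of the eigenspaces of $T_\Omega$ whose eigenvalues exceed $\theta$ in absolute value. Then $\|(I-E)T_\Omega\|\leq\theta$ and $\rank E\leq|\Omega||D|/\theta^2$.
\end{fact}
\begin{proof}
The first bound is the spectral theorem. For the second, $T_\Omega$ is given by a symmetric $0$-$1$ matrix with at most $|\Omega||D|$ ones, and the number of ones is the sum of the squares of the eigenvalues.
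\end{proof}

\begin{fact}\label{fact:pack}
A family of operators of norm at most $1$ on an $n$-dimensional Hilbert space, with pairwise distances at least $\eta>0$, has at most $(1+2/\eta)^{2n^2}$ members.
\end{fact}
\begin{proof}
The open balls of radius $\eta/2$ around these operators are disjoint and lie in a ball of radius $1+\eta/2$. Compare volumes in real dimension $2n^2$.
\end{proof}

We now come to the main lemma. Write $t_+=\max\{t,0\}$.

\begin{lemma}\label{lem:max}
Let $A\seq G$ be nonempty and finite, and define $T$ using $D=AA\inv$. There are a real number $\lambda$ and a function $u\colon G\to[0,1]$ such that $1\in\supp u\seq D^2$ and
\begin{equation}\label{eq:EL}
\tfrac{|A|}{3}\,u=(Tu-\lambda)_+\quad\text{everywhere on $G$.}
\end{equation}
\end{lemma}
\begin{proof}
Let $L=T-\frac{|A|}{3}I$. Choose $u$ to maximize $\langle Lu,u\rangle$ over the compact set of probability measures supported in $D^3$, and let $\lambda$ be the maximum. Fix $a\in A$. The set $X=aA\inv$ is contained in $D^3$ and satisfies $X\inv X=D$, so the uniform measure on $X$ attains the value $1-\frac13$. Thus $\lambda\geq\frac23$.

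Let $x\in D^3$. Differentiating along $(1-t)u+t\one_{\{x\}}$ at $t=0$ gives $Lu(x)\leq\lambda$. Since $\sum_xu(x)Lu(x)=\lambda$, we conclude that
\begin{equation}\label{eq:KKT}
Lu\leq\lambda\text{ on $D^3$,}\qquad Lu=\lambda\text{ on $\supp u$.}
\end{equation}
In particular, if $x\in\supp u$, then $xD$ has $u$-measure $Tu(x)\geq\lambda>\frac12$. So for $x,y\in\supp u$, the sets $xD$ and $yD$ intersect, which means $x\inv y\in D^2$.

Now fix $x\in\supp u$ and replace $u$ by its translate $x\inv u$. Then $1\in\supp u\seq D^2$. Since $L$ commutes with translations, $u$ is still a maximizer, and so \eqref{eq:KKT} still holds. Outside $D^3$, both $u$ and $Tu$ vanish. Altogether, $Tu-\lambda=\frac{|A|}{3}u$ on $\supp u$, and $Tu-\lambda\leq0$ at all other points of $G$. This is \eqref{eq:EL}.
\end{proof}

\section{Proof of Theorem \ref{thm:bdd}}\label{sec:bdd}

\begin{proof}[Proof of Theorem \ref{thm:core}]
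Let $D$, $T$, and $u$ be as in Lemma \ref{lem:max}, and set
\[
H=\{g\in G:gu=u\}.
\]
If $g\in H$ then $u(g)=u(1)>0$, and so $H\seq D^2$. It remains to show that $H$ is large.

Apply Fact \ref{fact:rank} with $\Omega=D^5$ and $\theta=|A|/(9r)$. By Proposition \ref{prop:Ruz}$(a)$, the resulting projection $E$ has rank at most $81r^2k^{10}=d$. Fix $a\in A$ and let $X=aA\inv$, so that $X\seq D$ and $X\inv X=D$.

\medskip
\noindent\emph{Claim}: If $g,h\in X$ and $gH\neq hH$, then $\|EgE-EhE\|\geq 2/(9kr)$.

\noindent\emph{Proof}: Let $q=h\inv g\in D$ and $w=qu-u$. Then $w$ is nonzero and supported in $D^3$. We estimate $z=(g-h)Tw$ from both sides.

Equation \eqref{eq:EL} holds for $qu$ as well as for $u$, and $t\mapsto t_+$ is $1$-Lipschitz. Subtracting, we get $|Tw|\geq\frac{|A|}{3}|w|$ pointwise. Let $v=Tw=(q-I)Tu$, and let $s\leq r$ be the order of $q$. Then $\sum_{i=0}^{s-1}q^iv=0$, and so
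\[
s\|v\|=\Big\|\sum_{i=0}^{s-1}(v-q^iv)\Big\|\leq\sum_{i=0}^{s-1}i\,\|qv-v\|\leq\frac{sr}{2}\|qv-v\|.
\]
Since $z=h(qv-v)$, it follows that
\begin{equation}\label{eq:lower}
\|z\|\geq\frac2r\|Tw\|\geq\frac{2|A|}{3r}\|w\|=6\theta\|w\|.
\end{equation}

On the other hand, $w$ and $(g-h)w$ are supported in $D^4$, so $T$ and $T_\Omega$ agree on them. Thus $z=T_\Omega(g-h)w=(g-h)T_\Omega w$. Using the first expression in $(I-E)z$ and the second in $Ez$, we obtain
\[
z=(I-E)T_\Omega(g-h)w+E(g-h)(I-E)T_\Omega w+E(g-h)E\,T_\Omega w.
\]
The first two terms each have norm at most $2\theta\|w\|$, and $\|T_\Omega\|\leq|D|\leq k|A|$. So
\[
\|z\|\leq\big(4\theta+k|A|\,\|E(g-h)E\|\big)\|w\|.
\]
Together with \eqref{eq:lower}, this gives $\|E(g-h)E\|\geq2\theta/(k|A|)=2/(9kr)$.\hfill$\dashv$

\medskip
The operators $EgE$ act on the range of $E$ and have norm at most $1$. By the claim and Fact \ref{fact:pack}, $X$ meets at most $(1+9kr)^{2d^2}$ left cosets of $H$. Therefore $|A|=|X|\leq(10kr)^{2d^2}|H|$.
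\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bdd}]
Let $C$ be as in Lemma \ref{lem:reduce}. Theorem \ref{thm:core}, applied to $C$ with $k^6$ in place of $k$, gives a subgroup $H\seq W\seq V^4$ such that $|A|\leq\exp((2kr)^{O(1)})|H|$. By Proposition \ref{prop:Ruz}, the number of left cosets of $H$ meeting $V^m$ is
\[
M=\frac{|V^mH|}{|H|}\leq\frac{|V^{m+4}|}{|H|}\leq(3k^3)^m\exp((2kr)^{O(1)}).
\]
This proves $(a)$. If $\Sigma=V^m$ then $[\Sigma:H]=M$, and the kernel of the action of $\Sigma$ on $\Sigma/H$ satisfies $(b)$.
\end{proof}

\section{Proof of Theorem \ref{thm:gen}}\label{sec:gen}

We first recall Jordan's theorem, with the classical proof of Bieberbach and Frobenius. See \cite{Mul} for its history, and for a variant giving the same constant.

\begin{fact}[Jordan]\label{fact:Jordan}
A finite group $\Gamma$ of unitary $n\times n$ matrices has an abelian normal subgroup of index at most $25^{n^2}$.
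\end{fact}
\begin{proof}
Let $S=\{a\in\Gamma:\|a-I\|<\frac12\}$. Then $\langle S\rangle$ is normal. Elements of distinct cosets of $\langle S\rangle$ are at distance at least $\frac12$, so the index is at most $25^{n^2}$ by Fact \ref{fact:pack}.

Suppose some $a\in S$ fails to commute with some $b\in S$. Keeping $a$ fixed, choose such a $b$ with $\|b-I\|$ minimal. The element $c=a\inv bab\inv$ satisfies
\[
\|c-I\|=\|(b-I)(a-I)-(a-I)(b-I)\|\leq2\|a-I\|\|b-I\|<\|b-I\|,
\]
and so it commutes with $a$. Hence $a$ and $ac=bab\inv$ are distinct commuting unitary matrices. They therefore have a common unit eigenvector $v$, with respective eigenvalues $\mu\neq\nu$. Now $v$ and $b\inv v$ are eigenvectors of $a$ with eigenvalues $\mu$ and $\nu$, so they are orthogonal. This gives $\|b-I\|\geq\sqrt2$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:Bohr}
Let $G$ be a finite group, and let $A\seq G$ have size at least $\alpha|G|>0$. Then there are an integer $1\leq n\leq16\alpha^{-2}$ and a normal subgroup $H\leq G$ of index at most $25^{n^2}$ such that $(AA\inv)^2$ contains an $(\alpha/13,n)$-Bohr neighborhood in $H$. If $G$ is abelian, then one can take $H=G$.
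\end{proposition}
\begin{proof}
This time, define $T$ using $D=A\inv A$. Apply Fact \ref{fact:rank} with $\Omega=G$ and $\theta=|A|/4$, and let $n=\rank E$. Then $n\leq16\alpha^{-2}$, and $n\geq1$ because the constant functions have eigenvalue $|D|>\theta$. Since $T$ commutes with $G$, the range of $E$ is $G$-invariant. Let $\rho$ be the resulting $n$-dimensional unitary representation.

Suppose $g\in G$ and $\|\rho(g)-I\|<\alpha/2$. Then
\[
\|(g-I)T\|\leq\|(g-I)E\|\,\|T\|+2\|(I-E)T\|<\tfrac{\alpha}{2}|G|+\tfrac12|A|\leq|A|.
\]
We also have $\langle T\one_A,\one_A\rangle=|A|^2$, since $A\seq xD$ for all $x\in A$. As $\|\one_A\|^2=|A|$, it follows that $\langle gT\one_A,\one_A\rangle\neq0$. So $A$ meets $gAD$, and hence $g\in ADA\inv=(AA\inv)^2$.

Let $H$ be the preimage under $\rho$ of the subgroup of $\rho(G)$ given by Fact \ref{fact:Jordan}, or let $H=G$ if $G$ is abelian. In a suitable orthonormal basis, $\rho(h)$ is diagonal for all $h\in H$. Its diagonal entries $e^{2\pi i\tau_j(h)}$ define a homomorphism $\tau\colon H\to\T^n$. If $d_n(0,\tau(h))<\alpha/13$, then $\|\rho(h)-I\|<2\pi\alpha/13<\alpha/2$, and so $h\in(AA\inv)^2$.
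\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
By Proposition \ref{prop:Ruz}, the group $\Sigma=V^m$ is finite, of order at most $(3k^3)^m|A|$. So the set $C\seq\Sigma$ from Lemma \ref{lem:reduce} satisfies $|C|\geq\alpha|\Sigma|$. Apply Proposition \ref{prop:Bohr} to $C$ in $\Sigma$, and recall that $(CC\inv)^2\seq W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
The set $A$ satisfies $(2)$ with $k=\alpha\inv$. So Lemma \ref{lem:reduce} gives $C\seq G$ with $|C|\geq\alpha^4|G|$ and $(CC\inv)^2\seq W(A)$. For $(b)$, apply Proposition \ref{prop:Bohr} to $C$ in $G$. For $(a)$, Theorem \ref{thm:core} gives a subgroup of index $O_{r,\alpha}(1)$ inside $(CC\inv)^2$, and we intersect its conjugates.
\end{proof}

\section{Final remarks}\label{sec:final}

\subsection{Quantitative bounds}
Effective bounds for Theorems \ref{thm:dense}, \ref{thm:bdd}, and \ref{thm:gen} are asked for in \cite[Section 9.1]{Con}. We have not tried to optimize ours, and for abelian groups they are far weaker than those of Sanders \cite{SanBR}.

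The one inexplicit constant in the regularity lemma \cite[Theorem 1.6]{Con}, for sets of bounded VC-dimension, comes from Theorem \ref{thm:bdd}$(a)$. That result is therefore now effective. Similarly, Proposition \ref{prop:Bohr} gives bounds in the form of Bogolyubov's Lemma that Conant and Terry \cite{CT} identify as the only ineffective step in their proof of NIP arithmetic regularity.

\subsection{Approximate groups}
If $A$ is a finite $K$-approximate subgroup, then $A=A\inv$ and $|A^3|\leq K^2|A|$. Suppose the elements of $A^2$ have order at most $r$. By Theorem \ref{thm:bdd}$(a)$, $A$ is covered by $\exp((2Kr)^{O(1)})$ left cosets of a subgroup contained in $A^4$. This is \cite[Theorem 6.15]{BGT} with an explicit bound.

We have not reproved the structure theorem of \cite{BGT} for unrestricted approximate groups. However, Lemma \ref{lem:max} holds in every group, and the bound on orders is used only to obtain \eqref{eq:lower}. It would be interesting to know whether the function $u$ leads to an effective proof of that theorem as well.

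\end{document}
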